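# Price's law for extremal black holes with large data in spherical symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dafermos and Rodnianski proved that a spherically symmetric Einstein–Maxwell–scalar field black hole either obeys Price's law or is extremal in the limit. Decay in the extremal case has been known only for small data. We prove it for data of any size. Every asymptotically extremal black hole in this model converges to extremal Reissner–Nordström, up to and including the event horizon, and has a finite asymptotic Aretakis charge. We also find the leading late-time tails, which show that our rates are sharp.

## 1. Introduction

### Setting

Consider a smooth solution of the Einstein–Maxwell–neutral massless scalar field system with metric $-\Omega^2du\,dv+r^2g_{S^2}$, scalar field $\phi$ and constant charge $e\neq0$. By scaling we take $|e|=1$. Put
$$\nu=\partial_ur,\quad \lambda=\partial_vr,\quad D=-\frac{4\lambda\nu}{\Omega^2}=1-\frac{2\varpi}r+\frac1{r^2},\quad \kappa=-\frac{\Omega^2}{4\nu},\quad\gamma=\frac{\Omega^2}{4\lambda},$$
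$$\psi=r\phi,\qquad h=\lambda^{-1}\partial_v\psi,\qquad Y=\nu^{-1}\partial_u .$$
Here $\varpi$ is the renormalized Hawking mass. A *black hole exterior* is a solution on $[u_0,u_{\mathcal H}]\times[v_0,\infty)$ such that:

- $r>0$ and $\nu<0$;
- $r\to\infty$ on each outgoing ray $u<u_{\mathcal H}$, while $r$ is bounded on the event horizon $\mathcal H=\{u=u_{\mathcal H}\}$;
- $r^2h$ is bounded on the initial cone $C_{\rm out}=\{u=u_0\}$.

This is the setting of [6, §2], with decay exponent $\omega=2$ and without its last assumption $r_+\ne|e|$. Nothing is assumed small. The limits $r_+,\varpi_+$ of $r,\varpi$ along $\mathcal H$ exist by monotonicity. Either $r_+>1$ (the subextremal case) or $r_+=\varpi_+=1$ (the extremal case); see Lemma 1.

### Previous results

Dafermos and Rodnianski [6] proved large-data decay in the subextremal case. Luk–Oh [10] and Gautam [9] refined it. These proofs use the redshift effect, which vanishes at extremality.

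On a fixed extremal background, Aretakis [5] discovered the horizon instability, Angelopoulos [1] treated small semilinear waves, and Angelopoulos–Aretakis–Gajic [2] found the tails of linear waves.

For the coupled system, following the numerical work [12], Angelopoulos–Kehle–Unger [3] proved codimension-one stability of extremal Reissner–Nordström and persistence of the Aretakis instability. Their data are small, and their rates lose a power, for example $|\varpi-1|\lesssim v^{-3+\epsilon}$ and $|\kappa-1|\lesssim v^{-1+\epsilon}$ on $\mathcal H$. In [4, §1.1.2] they state the expectation that *all* black holes in this model are asymptotically Reissner–Nordström, and they prove it for small scalar fields. Decay on the horizon of general asymptotically extremal solutions was also raised as an open problem by Gajic–Luk [8].

### The result

Fix a curve $\Gamma$ on which $r$ is constant and slightly larger than $1$. To the future of a late point of $\Gamma$, normalize the coordinates by $u=v$ and $\kappa=\gamma=1$ on $\Gamma$. Let $r_0(x)$ solve $r_0'=D_0(r_0)$, where $D_0(r)=(1-1/r)^2$, with $r_0(0)=r|_\Gamma$.

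**Theorem.** *For every black hole exterior with $r_+=1$, the horizon is $\{u=\infty\}$, and the following hold when $\min(u,v)$ is large. Constants depend on the solution.*

**(a) Decay.** *For $v\le u\le\infty$,*
$$|\phi|\lesssim\frac{1+u-v}{uv},\quad|\partial_v\phi|\lesssim v^{-2},\quad|Y\phi|\lesssim1,\quad|\kappa-1|\lesssim v^{-1},\quad|\varpi-1|\lesssim v^{-3}.$$
*For $u\le v$,*
$$|\phi|\lesssim\frac1{uv},\qquad|h|\lesssim v^{-2},\qquad|\kappa-1|+|\gamma-1|+|\varpi-1|\lesssim u^{-3}.$$

**(b) Aretakis instability.** *There is $H\in\mathbb R$ such that, on $\mathcal H$,*
$$Y\psi=H+O(v^{-1}),\qquad v^{-1}Y^2\psi\to-2H,\qquad v\phi\to-H.$$

**(c) Tails.** *Suppose $I=\lim r^2h$ exists on $C_{\rm out}$; for compactly supported data $I=0$. Then $u\psi(u,\infty)\to I$ and, locally uniformly in $(u,v)$,*
$$\lim_{t\to\infty}t^2\phi(t+u,t+v)=I-\frac H{r_0(v-u)-1}.$$
*On $\mathcal H$,*
$$v^2\partial_v\phi\to H,\qquad v^3(1-\varpi)\to H^2/6,\qquad v^2(1-r)\to H^2/6 .$$

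In $(v,r)$ coordinates the metric is $-4\kappa^2D\,dv^2+4\kappa\,dv\,dr+r^2g_{S^2}$. So (a) gives uniform convergence to extremal Reissner–Nordström, with $2v$ as Eddington–Finkelstein time. Together with [6], this shows that **every black hole exterior in this model settles down to Reissner–Nordström**.

Parts (a) and (b) are new for large data. The rates in (a) and the tails also improve on [3] for small data. The horizon rates for $\phi$, $\partial_v\phi$ and $\varpi$ are attained when $H\neq0$, which does occur [3]. We do not study the faster decay expected when $H=I=0$.

### Method

The starting point is the key idea of [1], which bounds $Y\phi$ without a redshift. One integrates along outgoing rays and integrates by parts, in the linear term and in the null form, until $\phi$ appears undifferentiated against the measure $d\nu$. In [1] this measure is controlled because $\nu$ is monotone. On a dynamical spacetime $\nu$ need not be monotone, but $-r\nu$ has at most one turning point on each outgoing ray. This is enough, and it requires no smallness (Lemma 3).

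It follows that the field is controlled by a single function $w(t)$, the rate at which the initial ingoing cone is swept out as seen from $\Gamma$ (Section 4). At first we know only that $w$ is integrable and tends to zero. A Riccati inequality, in which the Bondi mass has a favourable sign, then forces $w\lesssim t^{-2}$ (Section 5).

We also use the $r^{-3}$ Morawetz multiplier of [5, 1], the normalization on $\Gamma$ of [3], and the $r^p$ estimate of [7]. The Riccati argument was suggested by two-dimensional dilaton gravity [11]. The function $b$ in Section 4 is modelled on Tao's frequency envelopes.

## 2. Equations and convergence of the mass

Set
$$y=\tfrac12(r^2-1),\quad f(y)=r+r^{-1}-2,\quad m=\varpi-1,\quad k=2r^{-2}(\varpi-r^{-1}),$$
$$n=-r\nu,\quad\ell=r\lambda,\quad W=\tfrac14r\Omega^2,\quad\theta=r\partial_v\phi,\quad\zeta=r\partial_u\phi .$$
Then $f\geq0$, $f(y)=y^2+O(y^3)$, and $f'(y)$ has the sign of $y$. Also $\kappa=W/n$, $\gamma=W/\ell$, $\lambda=\kappa D$ and $\nu=-\gamma D$. The field equations read
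$$\partial_uy=-n,\qquad\partial_vy=\ell,\qquad\partial_vn=-\partial_u\ell=Wf'(y),\tag{2.1}$$
$$\partial_u(n/W)=\zeta^2/W,\qquad\partial_v(\ell/W)=-\theta^2/W,\tag{2.2}$$
$$\partial_u\partial_v\log W=-Wf''(y)-2\partial_u\phi\,\partial_v\phi,\tag{2.3}$$
$$\partial_v\zeta=n\theta/r^2,\quad\partial_u\theta=-\ell\zeta/r^2,\quad\partial_u\partial_v\psi=\phi\,\partial_v\nu,\quad\partial_v\nu=k\kappa\nu.\tag{2.4}$$
They imply
$$rD=n\ell/W=f(y)-2m,\qquad2\partial_vm=\theta^2/\kappa,\qquad2\partial_um=-\zeta^2/\gamma.\tag{2.5}$$
With $r$ as parameter along outgoing rays,
$$r\frac{d\phi}{dr}=h-\phi,\qquad2\frac{dm}{dr}=D(h-\phi)^2,\qquad\frac{d\log\gamma}{dr}=\frac{(h-\phi)^2}r.\tag{2.6}$$
Along ingoing rays,
$$\frac{dh}{dr}=\frac kD(\phi-h).\tag{2.7}$$

By (2.2), $\ell>0$ off $\mathcal H$, and hence $D>0$ there. By (2.6), $m$ is bounded on $C_{\rm out}$. By (2.5) it is bounded everywhere.

**Lemma 1.** *For each $R$, $m\to m_+:=\varpi_+-1$ uniformly on $\{r\le R\}$ as $v\to\infty$. Either $r_+>1$ or $r_+=\varpi_+=1$.*

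*Proof.* Put $A_1=2\partial_vm=n\theta^2/W$ and $A_2=-2\partial_um=\ell\zeta^2/W$. Then
$$\partial_uA_1=-\partial_vA_2=\frac{\theta^2\zeta^2}W-\frac{2n\ell\theta\zeta}{r^2W},\qquad\frac{2n\ell|\theta\zeta|}W\le nA_1+\ell A_2 .$$
Hence
$$\partial_u(r^{-3}A_1)-\partial_v(r^{-3}A_2)\ge r^{-5}(nA_1+\ell A_2)+2r^{-3}\theta^2\zeta^2/W\ge2r^{-3}|\partial_u\partial_vm| .$$
The boundary fluxes on any rectangle are bounded because $m$ is bounded and monotone on null rays. So $\partial_u\partial_vm$ is integrable on $\{r\le R\}$.

If $r(u,v)\le R$ and $v\ge v_1$, integrating over $[u,u_{\mathcal H}]\times[v_1,v]$ gives
$$|m(u,v)-m(u_{\mathcal H},v)|\le|m(u,v_1)-m(u_{\mathcal H},v_1)|+\iint_{r\le R,\,v\ge v_1}|\partial_u\partial_vm| .$$
As $v\to\infty$ in $\{r\le R\}$, we have $u\to u_{\mathcal H}$. Letting $v\to\infty$ and then $v_1\to\infty$ proves the first claim.

Let $y_+$ correspond to $r_+$. Since $D\ge0$, we get $f\ge2m_+$ on $[y_+,\infty)$. Suppose $f(y_+)>2m_+$. Then $D$ has a positive lower bound on some set $\{y\le y_++\eta,\ v\ge v_1\}$. There $|\partial_u\log\ell|=n|f'|/(rD)\lesssim n$, so $\ell(u,v)\lesssim\ell(u_{\mathcal H},v)$. The right side is integrable in $v$. Taking $v_1$ large and then $u$ close to $u_{\mathcal H}$ gives an exterior outgoing ray that never reaches $y_++\eta$, a contradiction.

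Thus $f(y_+)=2m_+$ and $f'(y_+)\ge0$, which gives the dichotomy. ∎

From now on $r_+=1$ and $m_+=0$. We write $C_0$ for absolute constants. Fix $\delta>0$ so that $\frac32\le f''\le\frac52$ on $[-\delta,\delta]$ and $C_0\delta$ is small for the finitely many $C_0$ below. Set $\Gamma=\{y=\delta\}$. Other constants $c,C>0$ may depend on $\delta$ and the solution.

**Lemma 2.** *On $\{y\ge\delta\}$ we have $D\ge c$ and $|\psi|+r^2|h|\lesssim1$. The limit $m_B(u)=m(u,\infty)$ decreases to $0$ as $u\to u_{\mathcal H}$.*

*Proof.* The bound on $D$ follows from boundedness of $m$ for large $r$, from Lemma 1 for bounded $r$ and large $v$, and from compactness elsewhere.

By (2.6) and Cauchy–Schwarz, $|\phi-\phi_\infty(u)|\lesssim r^{-1/2}$ for some $\phi_\infty(u)$. Along outgoing rays,
$$d\log|\nu|/dr=k/D=O(r^{-2}),\qquad d\zeta/dr=|\nu|\,d\phi/dr.$$
So $\partial_u\phi=O(1/r)$ locally uniformly in $u$, and $\phi_\infty(u)=\phi_\infty(u_0)=0$.

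If $q'$ precedes $q$ on an ingoing ray, (2.7) gives
$$|h(q)|\lesssim|h(q')|+\int_{r(q)}^{r(q')}|\phi|\,r^{-2}dr.\tag{2.8}$$
Thus $|h|\lesssim r^{-3/2}$, so $\psi$ is bounded. Then (2.8) gives $|h|\lesssim r^{-2}$.

Finally, $m_B$ is nonincreasing, and $m_B-m|_{r=R}=O(1/R)$ by (2.6). Lemma 1 gives $m_B\to0$. ∎

**Coordinates.** Choose a point of $\Gamma$ so late that $y\ge-\delta$ on its ingoing ray, up to $\mathcal H$. Define $t$ along $\Gamma$ by $dt=\kappa\,dv=\gamma\,du$, with $t=1$ at this point.

Since $\gamma$ increases in $v$, for every late $v$ we have
$$\int_\Gamma dt\ \ge\int_0^\delta\frac{dy}{f(y)+2|m(u_{\mathcal H},v)|}.$$
The right side tends to infinity with $v$, so $t$ ranges over $[1,\infty)$.

Relabel the null rays so that $u=v=t$ on $\Gamma$. In the *near region* $1\le v\le u$ we have $|y|\le\delta$ and $\kappa,\gamma\le1$. In the *far region* $1\le u\le v$, (2.6) and Lemma 2 give $1\le\gamma\lesssim1$. Hence
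$$|\nu|\asymp1,\qquad r\asymp1+v-u\qquad\text{in the far region}.\tag{2.9}$$

## 3. The characteristic estimate

Define
$$w(t)=n(t,1),\qquad\mu(t)=m(t,t),$$
$$J(t)=\sup_{1\le v\le t}(n|\phi|)(t,v)+\int_1^t|\phi\,\partial_vn|(t,v)\,dv,\qquad S(t)=J(t)+\sup_{v\ge t}|h(t,v)| .$$
Note that $\int_1^\infty w\,dt\le2\delta$, and that $|\phi|+|\theta|\lesssim S$ on $\Gamma$. Smoothness up to $\mathcal H$ gives $|\zeta|+|\partial_u\psi|\lesssim w$ on $\{v=1\}$.

By (2.1), along an outgoing ray $n$ decreases while $y<0$ and increases while $y>0$. Therefore:

**(V)** On an outgoing segment, both the supremum and the total variation of $n$ are at most the sum of its endpoint values.

In the near region put
$$a=-\partial_u\log W,\qquad X(u,v)=2\int_v^u\partial_u\phi\,\partial_v\phi\,dv' .$$
Since $\gamma=1$ on $\Gamma$, there we have $\partial_u\log\gamma=-\partial_v\log\gamma=-\theta^2/\ell$. Using $W=\gamma\ell$, (2.3) and (2.2), we obtain
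$$a=f'(\delta)+\frac{\theta^2}{\ell}(u,u)-\int_v^uWf''(y)\,dv'-X,\qquad\partial_un=-an+\zeta^2.\tag{3.1}$$

**Lemma 3.** *In the near region $\phi$ is bounded, and*
$$|\partial_u\psi|+|\zeta|+|X|\lesssim(w+J)(u),\qquad n|X|\lesssim(w+J)^2(u).$$

*Proof.* Integrate $\partial_u\partial_v\psi=-\phi\,\partial_v(n/r)$ over $[v,u]\times[1,v]$. By (V),
$$\iint|\partial_v(n/r)|\le C_0\int_v^u\big(n(u',1)+n(u',v)\big)du'\le4C_0\delta .$$
Three corners of this rectangle lie on $\Gamma\cup\{v=1\}$, where $\psi$ is bounded. Hence $\sup|\psi|\le C+\frac12\sup|\psi|$ on each triangle $1\le v\le u\le u_1$. So $\phi$ is bounded.

Integrating only in $v$ gives
$$\partial_u\psi(u,v)=\partial_u\psi(u,1)-\int_1^v\phi\,\partial_v(n/r)\,dv'.\tag{3.2}$$
This bounds $\partial_u\psi$ and $\zeta=\partial_u\psi+n\phi/r$.

For the null form, (2.4) gives
$$2\partial_u\phi\,\partial_v\phi=\partial_v\Big(\frac{2\phi\zeta}r-\frac{n\phi^2}{r^2}\Big)+\frac{2\ell\phi\zeta}{r^3}+\phi^2\partial_v\frac n{r^2}.$$
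Therefore $|X(u,v)|\lesssim(w+J)\sup_{v\le v'\le u}|\phi(u,v')|$. For $v'\ge v$ we have $n(u,v)\le w(u)+n(u,v')$ by (V), so $n(u,v)|\phi(u,v')|\lesssim w+J$. Both bounds on $X$ follow. ∎

**Lemma 4.** *As $t\to\infty$, $w(t)\to0$ and $S(t)\to0$. Evaluated at $(t+u,t+v)$, we have $\kappa,\gamma\to1$ and $r\to r_0(v-u)$, locally uniformly in $(u,v)$.*

*Proof.* In the near region $n\le rD\lesssim1$, so $w$, $J$ and $a$ are bounded. By (3.1),
$$(\log w)'=-a(t,1)+O(w).\tag{3.3}$$
Thus $w$ is Lipschitz and integrable, so $w\to0$.

Fix $0<\eta<\delta$. At late times $D\ge c_\eta$ on $\{y\ge\eta\}$. By (2.6),
$$|\phi|^2\le C_\eta\big(m_B-m|_{y=\eta}\big)\to0$$
uniformly on this set as $u\to\infty$. Then $h\to0$ uniformly there by (2.8). By (V), the part of $J$ coming from $\{y\le\eta\}$ is $\lesssim w+\eta^2+o(1)$. Hence $S\to0$.

On $\{\eta\le y\le\eta^{-1}\}$ we now have $\gamma\to1$ by (2.6). Also $\zeta\to0$ there, by Lemma 3 and $d\zeta/dr=|\nu|\,d\phi/dr$. Since $d\log\kappa/dy=\zeta^2/n^2$ on ingoing rays, $\kappa\to1$. The equations $\lambda=\kappa D$ and $\nu=-\gamma D$ then give the convergence of $r$. ∎

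## 4. The field is controlled by $w$

For a large parameter $K$, define $b=b_K$ by
$$b(t)^{-1/2}=\min_{1\le s\le t}\Big\{\max\big(Kw(s),S(s)\big)^{-1/2}+\frac{t-s}K\Big\}.\tag{4.1}$$
This function is continuous, tends to $0$, and dominates $Kw$ and $S$. For $s\le t$ it satisfies $b(t)^{-1/2}\le b(s)^{-1/2}+(t-s)/K$. So for large $t$,
$$b(t)\ge\frac{K^2}{4t^2},\qquad b(s)\le4b(t)\quad\text{if }0\le t-s\le\tfrac12Kb(t)^{-1/2}.\tag{4.2}$$
In this section constants are independent of $K$, but the meaning of "large $t$" may depend on $K$.

On the far part of $\{u=t\}$ we have $|h|\lesssim\min(b,r^{-2})$. Integrating from $\Gamma$ gives
$$|\psi|\lesssim\min(br,b^{1/2}),\qquad E(t):=\int_{r|_\Gamma}^\infty D(h-\phi)^2dr\lesssim b^{3/2}.\tag{4.3}$$
Since $m_B\ge0$,
$$2\mu=2m_B-E\ge-E.\tag{4.4}$$

**Lemma 5.** *Let $K$ and then $t$ be large, and put $\beta=b(t)$. There is $v_*\in(1,t)$ such that*
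$$n(t,v_*)=\beta/K,\qquad y(t,v_*)>0,\qquad2\mu(t)\le f(y(t,v_*))+\beta.$$
*Moreover, $|\phi|\lesssim\beta n^{-1/2}$ on $\{t\}\times[v_*,t]$.*

*Proof.* Let $v_*$ be the least $v\ge t-\frac12K\beta^{-1/2}$ with the following properties:

- $y(t,v)\ge0$;
- $n(t,v)\ge\beta/K$;
- $\kappa,\gamma\ge\frac12$ on the triangle $\{v\le v'\le u'\le t\}$.

On the triangle for $v_*$ we have $y\ge0$. So $n$ increases in $v$ and $\ell$ decreases in $u$. Also $n/\ell=\gamma/\kappa\in[\frac12,2]$. Hence $n,\ell\ge\beta/(4K)$ throughout the triangle.

Lemma 3 and (4.2) give $|\zeta|\lesssim\beta$ there. Integrating (2.4) from $\Gamma$, with $\int\ell\,du\le2\int n\,du\lesssim1$, gives $|\theta|\lesssim\beta$. Thus (2.2) and (2.5) yield
$$|\log\kappa|+|\log\gamma|\lesssim K^2\beta^{1/2},\qquad|m(t,v)-\mu(t)|\lesssim K\beta^{3/2}.\tag{4.5}$$

By (4.3)–(4.5), on $\{t\}\times[v_*,t]$ we have
$$n\le rD\le f(y)+CK\beta^{3/2}\le f(y)+n/2$$
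for large $t$. So $y\gtrsim n^{1/2}$ and $\partial_vn=\kappa nf'(y)\gtrsim n^{3/2}$. Integrating,
$$t-v\lesssim n(t,v)^{-1/2}\le K^{1/2}\beta^{-1/2}.$$

For large $K$ and $t$, every condition defining $v_*$ therefore holds strictly, except possibly $n\ge\beta/K$. By minimality $n(t,v_*)=\beta/K$. The bound on $\mu$ follows from $2m\le f(y)$ and (4.5). Finally, integrating $\zeta$ from $\Gamma$ gives $|\phi(t,v)|\lesssim\beta(1+t-v)\lesssim\beta n^{-1/2}$. ∎

This makes both ends of the cone $\{u=t\}$ negligible. Let $J_\eta$ be defined like $J$, using only points with $y\le\eta$. The segment $v\le v_*$ contributes $O(b/K)$, by (V). On the rest we use Lemma 5 and $n\lesssim\eta^2$, which holds once $t$ is large in terms of $\eta$. With (3.2) this gives
$$J_\eta(t)+\sup_{u=t,\ y\le\eta}|\partial_u\psi|\lesssim(\eta+K^{-1})\,b(t).\tag{4.6}$$

For $v\ge t$, apply (2.8) between $(1,v)$ and $(t,v)$. Where $r\le cKb(t)^{-1/2}$, (2.9), (4.2) and (4.3) give $|\phi|\lesssim b(t)$. Elsewhere $|\phi|\lesssim1/r$. Also $|h(1,v)|\lesssim t^{-2}$. Hence
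$$|h(t,v)|\lesssim\big(r(t,v)^{-1}+K^{-1}\big)b(t).\tag{4.7}$$

The region between the two ends is handled by a Liouville theorem. Let $V=(D_0D_0'/r)(r_0(v-u))$, so that $0<V\lesssim(1+|u-v|)^{-3}$.

**Lemma 6.** *Suppose $\Psi\in C^1(\{u\le0\})$ satisfies $|\Psi|\lesssim1+|u-v|$ and*
$$\partial_u\Psi=-\int_{-\infty}^vV\Psi\,dv',\qquad\partial_v\Psi=-\int_{-\infty}^uV\Psi\,du'.\tag{4.8}$$
*Then $\Psi=0$.*

*Proof.* Use the first equation where $u\ge v$ and the second where $v\ge u$, and integrate from the diagonal. This gives $|\Psi|\lesssim\log(2+|u-v|)$. Repeating the argument shows that $\Psi$ is bounded.

In this proof put $r=r_0$, $\theta=r\partial_v(\Psi/r)$ and $\zeta=r\partial_u(\Psi/r)$. Then
$$|\zeta|\lesssim(1+u-v)^{-1}\ \ (u\ge v),\qquad|\theta|\lesssim(1+v-u)^{-1}\ \ (v\ge u).\tag{4.9}$$
The equation $\partial_u\partial_v\Psi=-V\Psi$ gives $\partial_u\theta=-D_0\zeta/r$ and $\partial_v\zeta=D_0\theta/r$. So
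$$\partial_u\theta^2+\partial_v\zeta^2=0,\qquad\partial_u(r^{-3}\theta^2)-\partial_v(r^{-3}\zeta^2)\ge D_0r^{-4}(\theta^2+\zeta^2).$$
Integrating both relations over rectangles gives, for $t<0$,
$$\int_t^0\!\!\int_t^\infty D_0r^{-4}(\theta^2+\zeta^2)\,dv\,du\lesssim F(t):=\int_t^0\zeta^2(u,t)\,du+\int_t^\infty\theta^2(t,v)\,dv .$$

By (4.9), $F$ is bounded. So the integral on the left converges over the whole half-plane. Hence, along some sequence $t_j\to-\infty$, the version of $F(t_j)$ with the extra weight $D_0r^{-4}$ tends to $0$. The tails in (4.9) are uniformly square integrable, so $F(t_j)\to0$.

It follows that $\theta=\zeta=0$. Thus $\Psi/r$ is constant, and since $\Psi$ is bounded it vanishes. ∎

**Proposition 7.** *For every sufficiently large $K$, we have $S(t)<b_K(t)$ for all large $t$.*

*Proof.* Suppose not. Then there are $K_j\to\infty$ and $t_j\to\infty$ with $S(t_j)=b_{K_j}(t_j)=:\beta_j\le1$. We may take $t_j$ so late that the preceding estimates hold for $K_j$ on $[t_j-j,t_j]$. On $u\le0$ put
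$$\psi_j(u,v)=\beta_j^{-1}\psi(t_j+u,t_j+v).$$

By (4.2), (4.3) and Lemmas 3 and 4, on each compact set and for large $j$ we have:

- $|\psi_j|\le C(1+|u-v|)$, with $C$ independent of the compact set;
- $|\partial_u\psi_j|\lesssim1$ for $u\ge v$, and $|\partial_v\psi_j|\lesssim1$ for $v\ge u$;
- $\partial_u\partial_v\psi_j=-(V+o(1))\psi_j$.

So the $\psi_j$ are locally uniformly Lipschitz, and a subsequence converges locally uniformly to some $\Psi$.

Integrate the wave equation along null rays, starting where $|u-v|$ is large. By (4.6) and (4.7), the starting values of $\partial_u\psi_j$ and $\partial_v\psi_j$ can be made arbitrarily small. Hence the first derivatives converge locally uniformly, and $\Psi$ satisfies (4.8). By Lemma 6, $\psi_j\to0$ in $C^1_{\rm loc}$. With (4.6) and (4.7), this gives $S(t_j)/\beta_j\to0$, a contradiction. ∎

Fix such a $K$; constants may now depend on it. If the minimum in (4.1) is attained at $s$, then $b(s)=\max(Kw(s),S(s))$. For late $s$ this equals $Kw(s)$, by Proposition 7. So on every late interval $[t_1,t_2]$:

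**(E1)** If $b>Kw$ throughout, then $(b^{-1/2})'=1/K$.

**(E2)** If $B\ge Kw$, $B(t_1)\ge b(t_1)$ and $(B^{-1/2})'\le1/K$, then $b\le B$.

## 5. A Riccati inequality

### 5.1. The affine parameter

In the near region define
$$\rho(u,v)=\delta-\int_v^uW\,dv',\qquad\sigma(t)=\rho(t,1),\qquad G=\rho-\sigma,\qquad p=\theta/W .$$
We use $\rho\in[\sigma,\delta]$ as the coordinate on each outgoing ray. By (2.1) and (2.2),
$$\partial_\rho y=1/\gamma\ge1,\qquad\partial_\rho^2y=-p^2,\qquad\partial_\rho n=f'(y).$$
In particular $\rho-y=\int_\rho^\delta(\rho'-\rho)p^2d\rho'\ge0$, so $|\rho|\le\delta$.

Since $n=f(\delta)-2\mu$ on $\Gamma$, we may define
$$N:=n-f(\rho)+2\mu(u)=\int_\rho^\delta\big(f'(\rho')-f'(y)\big)d\rho'.$$
This function is nonincreasing in $\rho$, vanishes on $\Gamma$, and satisfies
$$N\ge\int_\rho^\delta(\rho'-y)\,d\rho'=\frac12\int_\rho^\delta(\rho'-\rho)^2p^2d\rho'.\tag{5.1}$$
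Comparing with its value at $\rho=\sigma$ gives
$$0\le N\le w+2\mu-f(\sigma),\qquad n\le f(\rho)+w.\tag{5.2}$$
In particular $\sigma\to0$.

Since $\partial_\rho y\ge1$, (V) gives $G^2/4\le\int_\sigma^\rho|f'(y)|\,d\rho'\le n+w$. At the point $v_*$ of Lemma 5 we therefore have $0<y\le\sigma+Cb^{1/2}$. Hence $\mu\le C(\sigma^2+b)$, and so $N\lesssim\sigma^2+b$.

From (3.1) and (5.1),
$$|a-f'(\rho)+X|\le C_0N+Cb^2.\tag{5.3}$$
With Lemma 3 and (3.3), this gives
$$a=f'(\rho)+O(\sigma^2+b),\qquad(\log w)'=-2\sigma+O(\sigma^2+b).\tag{5.4}$$

Differentiating the definitions at fixed $v$ yields
$$\partial_u\rho=-f(\rho)+2\mu+Z,\quad Z:=\int_\rho^\delta(a-f'(\rho'))\,d\rho',\qquad\partial_uG=-\int_\sigma^\rho a\,d\rho'.\tag{5.5}$$

**Lemma 8.** *At late times when $w\le\delta\sigma$,*
$$|Z|\le C_0\Big(\rho N+\int_\rho^\delta N\,d\rho'\Big)+Cb^2\log\frac1\rho,\qquad\partial_uN\le Cb^2 .$$

*Proof.* Here $\rho\geq\sigma>0$. Since $X=2\int_\rho^\delta p\zeta r^{-2}d\rho'$ and $|\zeta|\lesssim b$,
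$$\Big|\int_\rho^\delta X\,d\rho'\Big|\le Cb\int_\rho^\delta(\rho'-\rho)|p|\,d\rho'\le\int_\rho^\delta(\rho'-\rho)^2\rho'p^2d\rho'+Cb^2\log\frac1\rho .$$
By (5.1), the last integral is at most $6\int_\rho^\delta N+2\rho N$. With (5.3), this proves the first bound. In particular $|Z|\le C_0\delta N+Cb^2\log(1/\rho)$.

Next, (3.1) and (5.5) give
$$\partial_uN=-f'(\rho)(N+Z)-(a-f'(\rho))\,n+\zeta^2+2\mu'.$$
We have $2\mu'=(\theta^2-\zeta^2)|_\Gamma=O(b^2)$. Lemma 3 gives $n|X|\lesssim b^2$, and (5.2) gives $n\le3\delta\rho$. Using (5.3),
$$\partial_uN\le-(1-C_0\delta)\rho N+Cb^2\le Cb^2 .\qquad∎$$

The negative part of $\mu$ is bounded by $E/2$, by (4.4). We absorb it using the $r^p$ estimate with $p=1$.

**Lemma 9.** *Let $P(t)=\int rh^2dr$, taken over the far part of $\{u=t\}$. Then $P\lesssim b$, and $C_1P'\le-E+Cb^2$ for some constant $C_1>0$.*

*Proof.* The first claim follows from $|h|\lesssim\min(b,r^{-2})$. By (2.4) and (2.7),
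$$\partial_u(rh^2\lambda)=\lambda\nu\Big[h^2+\frac{rk}D(2h\phi-h^2)\Big].$$
The boundary term on $\Gamma$ is nonpositive, so
$$P'\le-c\int h^2dr+C\int r^{-1}(h^2+\phi^2)\,dr.$$
Hardy's inequality gives $\int\phi^2dr\lesssim b^2+\int h^2dr$. For a large fixed $R$, the error from $r\ge R$ is therefore absorbed, up to $Cb^2$. The error from $r\le R$ is $O(b^2)$ by (4.3). Finally, $E\lesssim b^2+\int h^2dr$. ∎

### 5.2. Integrability of $w$ produces a good time

**Lemma 10.** $\displaystyle\limsup_{t\to\infty}\frac{\sigma}{b\log(1/b)}=+\infty$.

*Proof.* Otherwise (5.4) and $\sigma\to0$ give $(\log w)'\ge-Cb\log(1/b)$ for all large $t$.

Put $z=\log(b/(Kw))\ge0$. Where $z>0$, (E1) and (4.2) give
$$z'\le-\frac{2b^{1/2}}K+Cb\log\frac1b\le-\frac{b^{1/2}}K\le-\frac1{2t}$$
for large $t$. So $z$ reaches $0$ and stays there.

Then $b=Kw$, and $(\log\log(1/b))'\le CKw$ is integrable. This contradicts $b\to0$. ∎

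### 5.3. Decay after the good time

**Proposition 11.** *For large $t$,*
$$b\lesssim t^{-2},\qquad\sigma\asymp t^{-1},\qquad|\mu(t)|+\sup_{1\le v\le t}|Z(t,v)|\lesssim t^{-3}.$$

*Proof.* **Step 1: the bootstrap.** Fix a small $\varepsilon>0$. By Lemma 10 there are arbitrarily late $t_1$ such that
$$\sigma(t_1)\ge\frac1T,\qquad\text{where }\beta=b(t_1),\quad T=\frac{\varepsilon}{\beta\log(1/\beta)}.$$
Then $\beta T\log T\le\varepsilon$. In Steps 1–3, constants are independent of $\varepsilon$ and $t_1$, and $o(1)$ refers to $t_1\to\infty$. Put
$$s=T+t-t_1,\qquad B(t)=\beta(T/s)^{3/2}.$$
Assume that on $[t_1,t_2]$
$$\sigma\ge\frac4{5s},\qquad b\le2B.\tag{5.6}$$

Then $b/\sigma\lesssim sB\le\beta T=o(1)$. So Lemma 8 applies, and (5.4) gives
$$a\ge\rho,\qquad(\log w)'\le-\frac3{2s}.$$
Hence $Kw\le B$. Also $(B^{-1/2})'\le\beta^{-1/2}/T=o(1)$. By (E2), $b\le B$, which improves the second assumption.

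**Step 2: a bound for $N$.** By (5.5) and $a\ge\rho$, we have $\partial_uG\le-G^2/2$. So
$$t-\max(v,t_1)\le2/G(t,v).$$
If $G(t,v)>4/(t-t_1)$, the ingoing ray $v$ therefore left $\Gamma$ after time $(t+t_1)/2$, and $t-v\le2/G$. Integrating $\partial_uN\le Cb^2$ along this ray gives
$$N(t,v)\lesssim G^{-1}\sup_{[(t+t_1)/2,\,t]}b^2\qquad\text{if }G>\frac4{t-t_1}.\tag{5.7}$$

Put $G_0=\min(\delta,4/(t-t_1))$. Using (5.2) for $G\le G_0$ and (5.7) elsewhere, Lemma 8 gives
$$|Z(t,1)|\le C_0(\sigma+G_0)\big(w+2\max(\mu,0)\big)+CB^2\log s .$$

**Step 3: the Riccati inequality.** Since $C_0(\sigma+G_0)\le2C_0\delta\le1$, the term containing $\max(\mu,0)$ is absorbed by the term $2\mu$ in (5.5). With (4.4),
$$\sigma'\ge-f(\sigma)-E-C(\sigma+G_0)B-CB^2\log s .$$
Put $\hat\sigma=\sigma-C_1P$, so that $\sigma-CB\le\hat\sigma\le\sigma$. Lemma 9 removes the term $E$, and we obtain
$$(1/\hat\sigma)'\le1+C\big(\sigma+sB+s^2B^2\log s+s^2G_0B\big).\tag{5.8}$$

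The first three error terms are uniformly $o(1)$; for the third, $s^2B^2\log s\le\beta^2T^2\log T$. The integral of the fourth is
$$\beta T^{3/2}\int_0^{t-t_1}(T+x)^{1/2}\min(\delta,4/x)\,dx\lesssim\beta T^{3/2}s^{1/2}\log T\le\varepsilon s .$$
Thus $1/\hat\sigma\le(1+C\varepsilon+o(1))\,s$. For small $\varepsilon$ and late $t_1$ this gives $\sigma\ge9/(10s)$. By continuity, (5.6) holds for all $t\ge t_1$.

**Step 4: sharp rates.** Now fix $\varepsilon$ and $t_1$. For large $t$, (5.8) reads
$$(1/\hat\sigma)'\le1+C\sigma+Ct^{-1/2}.$$
Wherever $1/\hat\sigma\ge t$, we have $\sigma\lesssim1/t$. Hence $1/\hat\sigma\le t+Ct^{1/2}$, and so $\sigma\ge t^{-1}-Ct^{-3/2}$.

Since $2x-Cx^2$ is increasing near $0$, (5.4) gives $(\log w)'\le-2/t+Ct^{-3/2}$. Thus $w\lesssim t^{-2}$. By (E2), applied to a large multiple of $t^{-2}$, we get $b\lesssim t^{-2}$.

Since $\mu\to0$ and $|\mu'|\lesssim b^2$, we have $|\mu|\lesssim t^{-3}$. Then (5.2) gives $\sigma\lesssim t^{-1}$ and $N\lesssim t^{-2}$. By (5.7), $N\lesssim t^{-4}/G$ for $G\ge C/t$. Lemma 8 now gives $|Z|\lesssim t^{-3}$. ∎

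## 6. Proof of the Theorem

### Part (a), near region

Take $v$ large. By Proposition 11, $\rho\gtrsim1/u$, and
$$\partial_u\rho=-f(\rho)+O(u^{-3})=-f(\rho)\big(1+O(1/u)\big),\qquad a=f'(\rho)+O(u^{-2}).$$
So $\rho\asymp(1+u-v)^{-1}$, and $u\rho\to1$ as $u\to\infty$ with $v$ fixed. Moreover,
$$\partial_u\log\big(W/f(\rho)\big)=O(u^{-2}+u^{-3}/\rho)=O(u^{-2}).$$
On $\Gamma$ we have $W=f(\delta)-2\mu$. Therefore
$$W=f(\rho)\big(1+O(1/v)\big)\asymp(1+u-v)^{-2}.\tag{6.1}$$

Lemma 3 gives $|\zeta|\lesssim u^{-2}$. Integrating from $\Gamma$ proves the bound on $\phi$. By (2.2),
$$\kappa^{-1}-1=\int_v^u\zeta^2W^{-1}du'\lesssim1/v.$$
So $n\asymp W\gtrsim u^{-2}$, and $|Y\phi|=|\zeta|/n\lesssim1$.

Let $\Theta(v)=\sup_u\int_v^u\theta^2dv'$, which is bounded by (2.5). From (2.2) and (6.1), $\ell\lesssim(1+u-v)^{-2}+\Theta(v)$. Then (2.4) gives
$$|\theta|\lesssim v^{-2}+\Theta(v)/v.$$
Applying this twice gives first $|\theta|\lesssim v^{-1}$ and $\Theta\lesssim v^{-1}$, and then $|\theta|\lesssim v^{-2}$ and $\Theta\lesssim v^{-3}$. By (2.5), $|m|\lesssim v^{-3}$.

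The quantities in (a) do not depend on the choice of the $u$ coordinate, so these bounds extend to $\mathcal H$. There $\ell\lesssim v^{-3}$, and hence $|y|\lesssim v^{-2}$. Since $y|_{\mathcal H}\le y\le\rho$, we also obtain
$$|k|\lesssim(1+u-v)^{-1}+v^{-2}.\tag{6.2}$$

### Part (a), far region

The bounds on $\phi$ and $h$ follow from (2.9), (4.3) and $b\lesssim t^{-2}$. Since $E\lesssim u^{-3}$, (2.6) gives the bounds on $m$ and $\gamma$.

Along outgoing rays $d(\partial_u\psi)/dr=-\gamma k\phi$, so $|\zeta|\lesssim u^{-2}$. Hence $\log\kappa=\int_u^v\zeta^2n^{-1}du'\lesssim u^{-3}$.

### Part (b)

By (2.4),
$$\partial_vY\psi=\kappa k(\phi-Y\psi).$$
On $\mathcal H$ the right side is $O(v^{-2})$. This gives the almost conservation law $Y\psi=H+O(1/v)$.

Since $[\partial_v,Y]=-\kappa kY$,
$$\partial_vY^2\psi=-2\kappa kY^2\psi+\kappa kY\phi+Y(\kappa k)(\phi-Y\psi).$$
On $\mathcal H$, $Y\kappa=\kappa r(Y\phi)^2$ is bounded, and
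$$Yk=-4\varpi r^{-3}+6r^{-4}+D(Y\phi)^2\to2.$$
So $\partial_vY^2\psi=O(v^{-2})Y^2\psi-2H+o(1)$, which gives $Y^2\psi/v\to-2H$.

For the tail, part (a), (6.1) and (6.2) give
$$|\partial_u\partial_v\psi|\lesssim\frac1{uv}\Big[\frac1{(1+u-v)^2}+\frac1{v^2(1+u-v)}\Big].\tag{6.3}$$
Fix a large $v_1$. By (6.1) and $\partial_u\psi=\nu Y\psi$,
$$u^2\partial_u\psi(u,v_1)=-H+O(1/v_1)+o(1)\qquad(u\to\infty).$$
Integrating (6.3) from $v_1$ to $v$ changes $u^2\partial_u\psi$ by $O\big((1+u-v)^{-1}+v_1^{-2}+u^{-1}\log u\big)$. Since $v_1$ is arbitrary,
$$u^2\partial_u\psi=-H+O\big((1+u-v)^{-1}\big)+o(1)\tag{6.4}$$
as $v\to\infty$, uniformly in $u\ge v$. Integrating from $\Gamma$ to $\mathcal H$ gives $v\phi|_{\mathcal H}\to-H$.

### Part (c)

Between $C_{\rm out}$ and $\{u=1\}$, at fixed $v$, the radius changes by $O(1)$ and $h$ changes by $O(r^{-3})$. In the far region $|\nu|=1+O(u^{-3}+r^{-1})$, so $r(1,v)/v\to1$. Thus $v^2h(1,v)\to I$.

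By (2.7) and part (a),
$$|h(u,v)-h(1,v)|\lesssim\frac1v\int_1^u\frac{du'}{u'(1+v-u')^2}.$$
Since $\partial_v\psi=\kappa Dh$, it follows that
$$v^2\partial_v\psi=I+O\big((1+v-u)^{-1}\big)+o(1)\tag{6.5}$$
as $u\to\infty$, uniformly in $v\ge u$. Integrating from $\Gamma$ gives $u\psi(u,\infty)\to I$.

As in Proposition 7, every sequence of the functions $t^2\psi(t+u,t+v)$ with $t\to\infty$ has a subsequence converging in $C^1_{\rm loc}$. By (6.4) and (6.5), the limit satisfies $|\Psi|\lesssim1+|u-v|$ and
$$\partial_u\Psi=-H-\int_{-\infty}^vV\Psi\,dv',\qquad\partial_v\Psi=I-\int_{-\infty}^uV\Psi\,du' .$$
The static solution $\Psi_0=r_0\big(I-H/(r_0-1)\big)$ satisfies the same conditions, because
$$\partial_v\Psi_0=-\partial_u\Psi_0=D_0I+H/r_0^2.$$
Lemma 6, applied to the time translates of $\Psi-\Psi_0$, gives $\Psi=\Psi_0$. This proves the limit of $t^2\phi$.

Finally, for $L\ge1$, (6.3) gives
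$$v^2|\partial_v\psi(\infty,v)-\partial_v\psi(v+L,v)|\lesssim L^{-1}+o(1).$$
Letting $v\to\infty$ and then $L\to\infty$ shows that $v^2\partial_v\psi|_{\mathcal H}\to H$. Since $\lambda\phi=O(v^{-4})$ on $\mathcal H$, also $v^2\partial_v\phi\to H$.

Integrating $2\partial_vm=\theta^2/\kappa$ gives $-v^3m\to H^2/6$. Then $v^3\ell=v^3\kappa(f(y)-2m)\to H^2/3$, and one more integration gives $v^2(1-r)\to H^2/6$. ∎
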